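# Analytic three-dimensional gravity waves at every angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iooss and Plotnikov constructed doubly periodic "diamond" gravity waves on deep water for almost every angle between the two generating wave trains. We construct them for every angle. This includes the resonant angles, where the linearized problem can have an infinite-dimensional kernel. The waves are real analytic. The excluded amplitudes in $(0,r)$ have measure $O(r^M)$ for any prescribed $M$, and measure $O(\exp(-r^{-1/4}/C))$ for almost every angle and for every resonant angle. We deduce that the Iooss–Plotnikov waves are analytic for a set of speeds of density one, and we give a version in finite depth.

## 1. The problem and the results

Fix $\theta\in(0,\pi/2)$ and put $c=\cos\theta$, $s=\sin\theta$, $K_\pm=(c,\pm s)$, $K=K_+$. A function is called periodic if its frequencies lie in
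$$\Gamma^*=\{k=(nc,ms):\ n,m\in\mathbb Z,\ n\equiv m \bmod 2\}.$$
The letters $n,m$ always denote the integers attached to $k$. The steady water wave problem without surface tension is
$$\begin{gathered}\Delta\Phi=0\ \text{ for }x_3<\eta(x_1,x_2),\qquad \nabla\Phi\to(1,0,0)\ \text{ as }x_3\to-\infty,\\ \partial_{\mathbf n}\Phi=0,\qquad \tfrac12(|\nabla\Phi|^2-1)+\mu x_3=0\qquad\text{on }x_3=\eta .\end{gathered}\tag{1.1}$$
Let $\psi$ be the trace of $\Phi-x_1$ on the surface. A *diamond wave* is a solution for which $\eta$ and $\Phi-x_1$ are periodic, $\eta$ is even in $x_1$ and $x_2$, and $\psi$ is odd in $x_1$ and even in $x_2$. This is the problem of [IP1] with a different unit of length. The parameter $\mu$ of [IP1] is our $\mu/c$.

Bifurcation occurs at $\mu=c^2$, where the dispersion relation is
$$\ell(k):=|k|-n^2=0 .$$
It has the roots $0$ and $\pm K_\pm$. Call $\theta$ *resonant* if there is another root. Such a root satisfies
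$$|n|\ge2,\qquad |m|>n^2,\qquad c^2=\frac{m^2-n^4}{m^2-n^2},\tag{1.2}$$
so that $|m|\ge6$. These harmonic resonances [R] occur at a dense set of angles, including $45^\circ$ and $60^\circ$. At $45^\circ$ there are infinitely many roots, namely $m=np$ with $p^2-2n^2=-1$.

### Previous results

- Iooss and Plotnikov [IP1, Theorem 1.3] proved the existence of diamond waves in $H^l$, $l\ge23$, for a set of amplitudes of density one at $0$. The angle must lie in a set of full measure defined by Diophantine conditions. All resonant angles are excluded, as is the angle $\theta_c\approx68^\circ$ at which the bifurcation changes direction.
- Alazard and Métivier [AM] proved that these waves are $C^\infty$. They identified analytic or Gevrey regularity as the main question left open [AM, §2.3]. The small divisor estimates of [IP1, AM] bound the relative measure of the excluded amplitudes in $(0,r)$ by $O(r^b)$ with $b<2/3$.
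- Iooss and Plotnikov [IP2] constructed asymmetric waves, again for almost all angles. Feola, Montalto and Terracina [FMT] constructed quasi-periodic travelling waves for most finite depths. They require a generic lattice and wave vectors of distinct lengths, which excludes diamond waves.
- In finite depth, Plotnikov [P] treated special parameter values for which there are no small divisors.

### New results

Put
$$\Omega_2=2c^2-\frac12+\frac{c(1-c)(2-3c^2-c^3)}{2-c}.\tag{1.3}$$

**Theorem 1.** *Let $\theta\in(0,\pi/2)$ be arbitrary and let $M\ge3$ be an integer. There are $\varepsilon_0,C>0$, a Borel set $\mathcal E\subset(0,\varepsilon_0)$, and diamond waves $(\eta_\varepsilon,\psi_\varepsilon,\mu_\varepsilon)$, $\varepsilon\in\mathcal E$, with the following properties.*

1. *The functions $\eta_\varepsilon,\psi_\varepsilon$ are holomorphic and bounded on $|\operatorname{Im}x|<1/4$. The family is Lipschitz in $\varepsilon$ in the supremum norm on this set.*
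2. *We have*
$$\eta_\varepsilon=2\varepsilon\cos(cx_1)\cos(sx_2)+O(\varepsilon^2),\qquad \mu_\varepsilon=c^2(1-2\Omega_2\varepsilon^2)+O(\varepsilon^3).$$
*If $\theta$ is not resonant, the waves agree with the formal power series solution up to $O(\varepsilon^{M+1})$.*
3. *For $r\le\varepsilon_0$ we have $|(0,r)\setminus\mathcal E|\le Cr^M$.*
4. *Suppose that, for some $p>0$, the nonzero numbers $n^p|\ell(k)|$, $n\ge2$, are bounded away from $0$. Then*
$$|(0,r)\setminus\mathcal E|\le C\exp\big(-r^{-1/(p+2)}/C\big).$$
*This hypothesis holds with $p=2$ for almost every $\theta$ and for every resonant $\theta$. It holds with some $p$ whenever $\cos\theta$ is algebraic.*

**Corollary 2.** *For each angle covered by [IP1, Theorem 1.3], the waves constructed there are real analytic for a set of values of $\mu$ of one-sided density one at the bifurcation point.*

**Theorem 3.** *Fix any $\theta$. For all finite depths $h$ outside a countable set, there are diamond waves $\eta_\varepsilon=2\varepsilon\cos(cx_1)\cos(sx_2)+O(\varepsilon^2)$ over a flat bottom that satisfy conclusions 1 and 3.*

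We do not prove existence for every small amplitude. Corollary 2 answers the question of [AM] on a set of density one, which may be smaller than the parameter set of [IP1].

### Method

The adapted coordinates, and the conjugation in Lemma 6, come from [IP1]. Treating the coordinates as unknowns follows [IP2]. We use Newton's method with an approximate inverse, as in Zehnder [Ze], and attach a local divisor to each singular Fourier site, as in Craig and Wayne [CW].

Two facts remove the conditions on $\theta$. First, distinct singular sites interact only at order $\varepsilon^3$. Second, the nonlinearity moves every resonant divisor away from zero at order $\varepsilon^2$, always in the same direction (Proposition 9). The interaction coefficient behind the second fact is classical [LP, Za, HGS]. We rederive it and prove the lower bound we need.

## 2. Function spaces and the Dirichlet–Neumann operator

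Constants $C$ may depend on $\theta$ and on the integer $J$ of Lemma 5. They do not depend on $k$, $\varepsilon$, the analytic widths or the iteration step.

Put $[k]=\max(|n|,|m|)$, so that $[k]\ge|k|$. For $0\le\sigma\le1$ and $t\ge0$, define
$$\varpi_{\sigma,t}(k)=e^{\sigma[k]+t\sqrt{[k]}},\qquad \|f\|_{\sigma,t}=\sum_k|\hat f_k|\varpi_{\sigma,t}(k),\qquad |Z|_{\sigma,t}=\sup_k\sum_l|Z_{lk}|\varpi_{\sigma,t}(l-k).$$
Here $Z_{lk}$ is the Fourier matrix of an operator $Z$. Both are algebra norms. Write $A_{\sigma,t}$ for the function space.

The number $|Z|_{\sigma,t}$ bounds the norm of $Z$ on $A_{\sigma',t'}$ for $\sigma'\le\sigma$, $t'\le t$. A derivative costs an arbitrarily small decrease of $t$, and
$$\|f\|_{\sigma-\delta,t}\le e^{t^2/(4\delta)}\|f\|_{\sigma,0}.\tag{2.1}$$

Our unknown is $w=(u,\mu,\nu)$, where $u$ is periodic with three components and $\mu,\nu$ are numbers. It is close to $w_*=(0,c^2,\nu_0)$, where $\nu_0=c^{-2}$.

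Call a function- or operator-valued map of $w$ *regular* if, whenever $0\le t<t'$, it is holomorphic and bounded in the $(\sigma,t)$ norm on a complex $(\sigma,t')$-ball about $w_*$, with radius and bound independent of $\sigma$. By Cauchy's formula it suffices to check the bound and the holomorphy of each Fourier coefficient or matrix entry. Derivatives of regular maps are bounded on smaller balls.

The surface is parametrized by $\mathbf r(y)=(y,0)+u(y)$. Let
$$\mathbf r_i=\partial_i\mathbf r,\qquad g_{ij}=\mathbf r_i\cdot\mathbf r_j,\qquad g=\det(g_{ij}),\qquad q=\sqrt{g_{11}},$$
and let $\mathbf n$ be the upward unit normal. Let $\Lambda\phi$ be $\sqrt g$ times the normal derivative of the finite-energy harmonic extension of $\phi$. At $u=0$ we have $\Lambda=|D|$. Put
$$\lambda(y,k)=(g_{22}k_1^2-2g_{12}k_1k_2+g_{11}k_2^2)^{1/2}.$$

**Lemma 4.** *The functions $e^{-ik\cdot y}\Lambda e^{ik\cdot y}-\lambda(\cdot,k)$ extend to regular maps of $u$, uniformly in $k$.*

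*Proof.* The case $k=0$ is trivial, so let $k\ne0$. Use the coordinates $x=\mathbf r(y)+z\mathbf e_3$, $z<0$. Put $B=(\mathbf r_1,\mathbf r_2,\mathbf e_3)$ and $\mathbb A=(\det B)(B^TB)^{-1}$. The harmonic extension $W$ of $\phi$ solves $\operatorname{div}(\mathbb A\nabla W)=0$, and $\Lambda\phi=(\mathbb A\nabla W)_3|_{z=0}$. Let
$$p=(\lambda-i\mathbb A_{31}k_1-i\mathbb A_{32}k_2)/\mathbb A_{33},\qquad \xi=(ik,p).$$
The adjugate of $\mathbb A$ is $B^TB$. Hence $\mathbb A\xi\cdot\xi=0$ and $(\mathbb A\xi)_3=\lambda$.

Fix $t<t''<t'$ and use the weight $\varpi=\varpi_{\sigma,t''}$. For small complex $u$ we have $\|p-|k|\|\le|k|/4$. The function $W^0=e^{ik\cdot y+zp}$ satisfies
$$\operatorname{div}(\mathbb A\nabla W^0)=(h_0+zh_1+z^2h_2)W^0,\qquad \|h_j\|\le C|k|^{j+1},$$
where the $h_j$ do not depend on $z$. Let $f$ be the integral of this expression from $-\infty$ to $z$. Expand $e^{z(p-|k|)}$ in powers and use $(|z||k|)^j/j!\le2^je^{|z||k|/2}$. The Fourier coefficients of $f$ in $y$ then satisfy
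$$|f_l(z)|\le\alpha_{l-k}\,e^{z|k|/4},\qquad \sum_d\alpha_d\varpi(d)\le C.\tag{2.2}$$

Give vector fields $H$ the norm $\sum_l\varpi(l-k)\|H_l\|_{L^2(-\infty,0)}$. Let $\Pi$ be the $L^2$-orthogonal projection onto gradients of functions vanishing at $z=0$. It acts on each mode $l$ separately, so it has norm at most one. Multiplication by $\mathbb A-I$ has small norm. Thus a Neumann series solves
$$\nabla W^1=-\Pi\big((\mathbb A-I)\nabla W^1+f\mathbf e_3\big)$$
holomorphically in $u$.

The field $H=\mathbb A\nabla W^1+f\mathbf e_3$ has norm at most $C|k|^{-1/2}$, and $\Pi H=0$. So $H$ is divergence free, which gives $|H_{l,3}(0)|^2\le|l|\,\|H_l\|_{L^2}^2$. For real $u$, the function $W^0+W^1$ is the harmonic extension of $e^{ik\cdot y}$, and
$$\Lambda e^{ik\cdot y}=\lambda e^{ik\cdot y}+(H_3-f)|_{z=0}.$$
The lemma follows from (2.2) and $|l|\le C|k|(1+[l-k])$, on lowering $t''$ to $t$. ∎

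It follows that $\Lambda|D|^{-1}$ is regular and equals $I$ at $u=0$, on functions of mean zero. Hence $\Lambda^{-1}$ is regular on those functions.

We also use the following **frequency rule**. In each map below, the Taylor term of degree $j$ in $u$ has frequencies that are sums of $j$ frequencies of $u$. For an operator, that term shifts frequencies by such sums. The rule holds for $\Lambda$ by translation covariance, and it is preserved by products, Fourier multipliers and power series.

## 3. The equations in adapted coordinates

Write ee, oe, eo, oo for parities in $(y_1,y_2)$. From now on $u$ has parities (oe, eo, ee). Repeated indices are summed over $1,2$. The operator $\partial_j^{-1}$ is the multiplier $1/(ik_j)$, taken to be zero when $k_j=0$.

The Neumann condition in (1.1) determines the trace of the potential and the surface velocity $v^i\mathbf r_i$:
$$\psi=-\Lambda^{-1}(\sqrt g\,\mathbf n\cdot\mathbf e_1),\qquad v^i=g^{ij}\partial_j(y_1+u_1+\psi).$$
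The normal derivative of $\frac12|\nabla\Phi|^2+\mu x_3$ is
$$a=v^iv^j\,\mathbf n\cdot\partial_i\partial_j\mathbf r+\mu\,\mathbf n\cdot\mathbf e_3 .$$
We solve $F(w)=0$, where
$$F_1=\tfrac12(g_{ij}v^iv^j-1)+\mu u_3,\qquad F_2=\frac{v^2}{v^1},\qquad F_3=\log\frac{\sqrt g\,(v^1)^2}{\nu\,a\,q}.$$
The map $F$ is regular, has parities (ee, oo, ee), and vanishes at $w_*$. The equation $F_1=0$ is Bernoulli's condition, so a real zero of $F$ gives a diamond wave. The other two equations select the parametrization.

**Normal variations.** Let $\dot{\mathbf r}=\zeta\mathbf n$ with $\zeta$ ee. Differentiate the weak form $\int\nabla\Phi\cdot\nabla\chi=0$ of the Neumann problem. This shows that $\dot\Phi$ has trace $\Lambda^{-1}\partial_i(\sqrt g\,v^i\zeta)$. Therefore
$$\dot F_1=v^i\partial_i\Lambda^{-1}Y(a\zeta)+a\zeta+\dot\mu u_3,\qquad Yf:=\partial_i(\sqrt g\,a^{-1}v^if).\tag{3.1}$$
Define
$$\mathbf L=\Lambda+\nu\,\partial_1(q\,\partial_1\,\cdot),\qquad \mathbf E=Y(v^j\partial_j\,\cdot)-\nu\,\partial_1(q\,\partial_1\,\cdot).$$
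Since $\sqrt g\,a^{-1}(v^1)^2=\nu qe^{F_3}$ and $v^2=F_2v^1$, the coefficients of the divergence-form operator $\mathbf E$ are $O(F)$. For $f$ ee and $\phi$ oe, choose
$$\zeta=a^{-1}(f-\dot\mu u_3-v^i\partial_i\phi).\tag{3.2}$$
Then (3.1) becomes
$$\dot F_1=f+v^i\partial_i\Lambda^{-1}\big(Yf-\dot\mu\,Yu_3-\mathbf L\phi-\mathbf E\phi\big).\tag{3.3}$$

**Tangential variations.** Let $\dot{\mathbf r}=X^i\mathbf r_i$ and $\dot\mu=0$. This is a reparametrization, so $v$ and the metric vary by their Lie derivatives along $X$. With $\partial_v=\partial_1+F_2\partial_2$, we obtain
$$\begin{aligned}\dot F_1&=X^i\partial_iF_1,\\ \dot F_2&=-\partial_1X^2+\{X^i\partial_iF_2-F_2\partial_2X^2+F_2\partial_vX^1\},\\ \dot F_3&=-2\partial_1X^1+\partial_2X^2-\frac{g_{12}}{g_{11}}\partial_1X^2-\frac{\dot\nu}\nu+\{X^i\partial_iF_3-2F_2\partial_2X^1\}.\end{aligned}\tag{3.4}$$
With the terms in braces dropped, the equations $\dot F_2=f_2$ and $\dot F_3=f_3$ can be solved for any $f_2$ oo and $f_3$ ee. Put
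$$\tilde f=f_3+\partial_2\partial_1^{-1}f_2-g_{12}f_2/g_{11}.$$
Write $\langle\cdot\rangle$ for the mean and $\langle\cdot\rangle_1$ for the mean in $y_1$. A solution, with $X$ of parities (oe, eo), is
$$X^1=-\tfrac12\partial_1^{-1}\tilde f,\qquad X^2=-\partial_1^{-1}f_2+\partial_2^{-1}\langle\tilde f\rangle_1,\qquad \dot\nu=-\nu\langle\tilde f\rangle.\tag{3.5}$$

Let $S_j=\{k:[k]\le j,\ n\equiv j\bmod2\}$.

**Lemma 5.** *Let $J\ge2$, with $J=2$ if $\theta$ is resonant. There is a real analytic curve $\bar w(\varepsilon)$ through $w_*$ such that $F(\bar w)=O(\varepsilon^{2J+2})$ in $A_{1,0}$. It has the form*
$$\bar u=\sum_{j=1}^{2J+1}\varepsilon^ju^{(j)},\qquad u_3^{(1)}=2\cos(cy_1)\cos(sy_2),$$
*where $u^{(j)}$ has frequencies in $S_j$, and $\bar\mu,\bar\nu$ are even in $\varepsilon$.*

*Proof.* By (1.2), the only nonzero roots of $\ell$ with $[k]\le2J+1$ are $\pm K_\pm$. At $w_*$, the map $\zeta\mapsto\dot F_1$ is the multiplier $c^2\ell(k)/|k|$, with value $c^2$ at $k=0$. It annihilates $u_3^{(1)}$.

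For $j\ge2$, the order $\varepsilon^j$ of $F_1$ consists of this multiplier applied to $u_3^{(j)}$, the term $\mu^{(j-1)}u_3^{(1)}$, and known terms with frequencies in $S_j$. Choose $\mu^{(j-1)}$ to cancel the components at $\pm K_\pm$. Then solve for $u_3^{(j)}$, with no components at $\pm K_\pm$.

Next, for $j\ge1$, formula (3.5) at $w_*$ solves the order $\varepsilon^j$ of $F_2$ and $F_3$. It determines $u_1^{(j)}$, $u_2^{(j)}$ and the $j$th coefficient of the product $\mu\nu$.

Finally, $K\notin S_j$ for even $j$ and $0\notin S_j$ for odd $j$. So the odd coefficients of $\mu$ and $\mu\nu$ vanish. ∎

Define $\nu_2$ by $\bar\nu=\nu_0(1-\nu_2\varepsilon^2+O(\varepsilon^4))$. For $\sigma\in[\frac12,1]$, call a real $w$ *admissible at $\varepsilon$* if
$$\|w-\bar w(\varepsilon)\|_{\sigma,2}\le\varepsilon^{J+1}.$$

## 4. The effective small divisors

Let $L_\nu$ and $V$ be the multipliers
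$$L_\nu(k)=|k|-\nu k_1^2,\qquad V(k)=1+k_1^2/|k|,\quad V(0)=1.$$
For $\nu$ near $\nu_0$,
$$V(k)\le C(1+|L_\nu(k)|).\tag{4.1}$$

**Lemma 6.** *There are operators $T,R$ that preserve parities, and preserve real functions when $w$ is real, such that*
$$T^{-1}q^{-1}\mathbf LT=L_\nu+R.$$
*The operators $T^{\pm1}-I$ and $RV^{-1}$ are regular functions of $(u,\nu)$ and vanish when $u=0$.*

*Proof.* For $\iota=\operatorname{sgn}k_2\in\{0,\pm1\}$, set
$$Te^{ik\cdot y}=b_\iota e^{ik\cdot y},\qquad b_\iota=q^{-1/2}e^{-i\iota\beta},\qquad \beta=\partial_1^{-1}\frac{g_{12}}{2\nu q^2}.$$
Here $q$ is ee, $g_{12}$ is oo and $\beta$ is eo. This gives the symmetries, and $T^{-1}$ is a Neumann series. Direct differentiation gives
$$e^{-ik\cdot y}\,\nu\partial_1\big(q\,\partial_1(b_\iota e^{ik\cdot y})\big)=\Big(-\nu qk_1^2+\iota k_1\frac{g_{12}}q\Big)b_\iota+\nu\partial_1(q\,\partial_1b_\iota).$$

As a function of $k$ with values in the algebra, $\lambda$ is homogeneous of degree one and smooth away from $0$. Hence $\|\lambda(\cdot,k+d)-\lambda(\cdot,k)\|\le C|d|$. Expanding $b_\iota$ in Fourier series and applying Lemma 4, we get
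$$e^{-ik\cdot y}\Lambda(b_\iota e^{ik\cdot y})=\lambda b_\iota+O(1).$$
Taylor's formula on the unit circle at $(0,\pm1)$ gives
$$\lambda=q|k|-\iota k_1g_{12}/q+O(k_1^2/|k|).$$
For $|k_1|\ge|k_2|$ this estimate is trivial. Adding these formulas, we obtain
$$e^{-ik\cdot y}\mathbf LTe^{ik\cdot y}=qb_\iota L_\nu(k)+O(V(k)).$$
So $RV^{-1}$ is regular. At $u=0$ we have $T=I$ and $\mathbf L=L_\nu$. ∎

On oe functions we use the basis
$$e_k=\sin(k_1y_1)\cos(k_2y_2),\qquad k\in\mathcal Q=\{k\in\Gamma^*:n\ge1,\ m\ge0\}.$$
From now on matrix norms refer to this basis. The preceding bounds remain valid, because folding $\Gamma^*$ onto a quadrant does not increase distances.

Put $\rho=s^2/20$, and restrict $\nu$ to the complex disc $|\nu c^2-1|<\rho$. Call $k\in\mathcal Q\setminus\{K\}$ *singular* if $|L_\nu(k)|\le\rho$. A singular site has $n\ge2$, because $n=1$ and $m\ge3$ imply $\ell(k)\ge\sqrt{1+8s^2}-1\ge2s^2$.

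**Lemma 7.** *If $k\in\mathcal Q$, $n\ge2$ and $|L_\nu(k)|<2\rho$, then $|L_\nu(l)|\ge2\rho$ on*
$$B_k=\{l\in\mathcal Q:0<[l-k]\le n\}.$$
*In particular $K\notin B_k$.*

*Proof.* Taking real parts, we may assume that $\nu$ is real. Suppose that $l=(n'c,m's)\ne k$ also satisfies $|L_\nu(l)|<2\rho$. If $n'\ne n$, then
$$[l-k]\ge\big||l|-|k|\big|\ge0.95(2n-1)-0.2>n.$$
If $n'=n$, then $|k|,|l|\ge0.95n^2-0.1\ge1.85n$. Hence $k_2\ge0.8|k|$ and $l_2\ge0.8|l|$. This gives $\big||l|-|k|\big|\ge0.8|l_2-k_2|\ge1.6s>4\rho$, a contradiction. ∎

For $k$ as in Lemma 7, let $G_k$ be the multiplier equal to $1/L_\nu(l)$ on $B_k$ and to $0$ elsewhere. By (4.1) and Lemma 6, $|RG_k|_{\sigma,1}\le C\|u\|_{\sigma,2}$. Define
$$\chi_k=(I+RG_k)^{-1}Re_k,\qquad \phi_k=e_k-G_k\chi_k .$$
These are holomorphic in $(u,\nu)$ for $u$ in a ball independent of $k$, and
$$\sum_l|(\chi_k)_l|\,\varpi_{\sigma,1}(l-k)\le C\|u\|_{\sigma,2}.\tag{4.2}$$
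Let $\varrho_k=(\chi_k)_k$, and let $\tau_k$ be the part of $\chi_k$ supported in $[l-k]>n$. Since $R\phi_k=\chi_k$,
$$(L_\nu+R)\phi_k=d_ke_k+\tau_k,\qquad d_k:=L_\nu(k)+\varrho_k.\tag{4.3}$$
The numbers $d_k$ are the effective small divisors.

**Lemma 8.** *If $w$ is admissible at a small $\varepsilon$ and $k$ is singular, then*
$$\sum_l|(\tau_k)_l|e^{\sigma[l-k]}\le C\varepsilon^{\min(n,J)+1}e^{-\sqrt n},\qquad |\varrho_k|\le C\varepsilon^2.\tag{4.4}$$
*Write $\tilde u=u-\varepsilon u^{(1)}$. If $w,w'$ are admissible at $\varepsilon,\varepsilon'\in[r/2,r]$ and $k$ is singular for both, then*
$$|\varrho_k-\varrho_k'|\le C\big(\|\tilde u-\tilde u'\|_{\sigma,2}+r|\varepsilon-\varepsilon'|+rn^2|\nu-\nu'|\big).\tag{4.5}$$

*Proof.* Freeze $\nu$. By (4.2), $\tau_k$ is bounded by $Ce^{-\sqrt n}$, in the norm of (4.4), on a fixed complex ball of functions $u$. By the frequency rule, $\varepsilon\mapsto\tau_k(\bar u(\varepsilon),\nu)$ vanishes to order $n+1$ at $0$. The Schwarz lemma gives the first bound at $\bar u$. By Cauchy's estimate, replacing $\bar u$ by $u$ adds at most $C\varepsilon^{J+1}e^{-\sqrt n}$.

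The frequencies of $u^{(1)}$ change the parity of $n$. Hence $\partial_u\varrho_k(0,\nu)u^{(1)}=0$. Since $\tilde u=O(\varepsilon^2)$, the second bound follows.

For (4.5), note that $\varrho_k$ is holomorphic on a disc of radius $1/(Cn^2)$ about each point of the segment $[\nu,\nu']$. On the segment from $w$ to $w'$, Cauchy's estimates therefore give
$$\partial_u\varrho_k=O(1),\qquad \partial_u\varrho_k\,u^{(1)}=O(r),\qquad \partial_\nu\varrho_k=O(rn^2).$$
Integrating along this segment proves (4.5). ∎

## 5. Every resonance is detuned

**Proposition 9.** *We have $\bar\mu=c^2(1-2\Omega_2\varepsilon^2)+O(\varepsilon^4)$. Moreover:*

*(a) If $k\in\mathcal Q$, $n\ge2$ and $\ell(k)=0$, then*
$$d_k(\bar w(\varepsilon))=2n^2\Theta_k\varepsilon^2+O_k(\varepsilon^3),\qquad\text{with }\Theta_k\ge\tfrac1{16}.$$

*(b) For every $\theta$, we have $\nu_2\ge\frac18$.*

*Proof.* **Step 1: the quartic coefficient.** Work in graph coordinates. Put $U=\mu^{-1/2}$, $\Omega=cU$, $\Psi=-U\psi$ and $Z=(\eta,\Psi)$. Zakharov's functional [Za] is
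$$\mathcal H(Z)=\big\langle\tfrac12\Psi\Lambda\Psi+\tfrac12\eta^2+U\Psi\partial_1\eta\big\rangle .$$
When the Neumann condition holds, its gradient is $(U^2F_1,0)$. The standard expansion of $\Lambda$ (see [IP1, Appendix A.2]) gives its cubic and quartic parts:
$$H_3=\tfrac12\big\langle\eta\,(|\nabla\Psi|^2-(|D|\Psi)^2)\big\rangle,$$
$$H_4=\tfrac12\big\langle(\eta|D|\Psi)\,|D|(\eta|D|\Psi)+\eta^2(|D|\Psi)\Delta\Psi\big\rangle .$$

Let $\mathcal A$ be the Hessian at $Z=0$, $\Omega=1$. If $|k|=n^2$ and $n\ge1$, then
$$z_k=(\cos k\cdot x,\ n^{-1}\sin k\cdot x)\in\ker\mathcal A.$$
The quadratic part of $\mathcal H(bz_k)$ is $\frac12(1-\Omega)b^2$. Define
$$H^{\rm eff}(Z)=H_4(Z)-\tfrac12\big\langle H_3'(Z)\cdot\mathcal A^{-1}H_3'(Z)\big\rangle .$$
Consider a component $(f\cos l\cdot x,\ h\sin l\cdot x)$ of $H_3'$, with $l_1=\omega c$. Completing the square shows that it contributes
$$-\frac{f^2}4-\frac{(\omega f+h)^2}{4\ell(l)}\tag{5.1}$$
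to $H^{\rm eff}$.

Let $K'$ be $K_+$ or $K_-$. For $Z=z_{K'}$ we have $H_4=\frac1{16}$, $l=2K'$, $f=\frac12$ and $h=0$. So $H^{\rm eff}(z_{K'})=\frac18$.

Now let $Z=z_{K'}+bz_k$ with $k\ne K'$, and write $k\cdot K'=n^2\xi$. The terms of $H_3'$ that are linear in $b$ have $l=k\pm K'$, $\omega=n\pm1$, and
$$f=\tfrac n2(\xi\pm1),\qquad h=\tfrac\omega2\,(n^2\mp n+1+n\xi-|l|).$$
Thus $\omega f+h=\frac\omega2\big(2n(\xi\mp1)-\ell(l)\big)$. The coefficient of $b^2$ in $H_4$ is
$$\tfrac1{16}\sum_\pm(n\pm1)^2|k\pm K'|-\tfrac18(n^4+1).$$
Adding (5.1), we find that the coefficient of $b^2$ in $H^{\rm eff}$ is $\kappa(n,\xi)/(2n)$, where
$$\kappa(n,\xi)=-\frac{n^3}4\Big[3+\xi^2-4\xi\Big(n+\frac1n\Big)+\sum_\pm\frac{2(n\pm1)^2(1\mp\xi)^2}{\ell(k\pm K')}\Big].\tag{5.2}$$

In graph coordinates, the approximate solution is $\varepsilon Z_1+\varepsilon^2Z_2+O(\varepsilon^3)$. Here $Z_1=z_{K_+}+z_{K_-}$, and $Z_2=-\mathcal A^{-1}H_3'(Z_1)$ has frequencies in $S_2$. Pairing the equation at order $\varepsilon^3$ with $Z_1$ gives
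$$\Omega=1+\big(\tfrac12+\kappa(1,2c^2-1)\big)\varepsilon^2+O(\varepsilon^4).$$
By (5.2),
$$\kappa(1,2c^2-1)=-3+5c^2-c^4+\frac{4s^4}{2-c}=\Omega_2-\tfrac12 .$$
This proves the formula for $\bar\mu=c^2/\Omega^2$. It agrees with [IP1], whose coefficient $\mu_1$ equals $-\Omega_2/(2c^3)$.

**Step 2: identification of $d_k$.** Fix $k$ as in (a). Error terms in this step may depend on $k$. Let $\mathcal H''$ be the Hessian at the approximate solution. Put
$$z=z_k+z_{(k_1,-k_2)},\qquad \dot Z=z-\varepsilon\mathcal A^{-1}H_3''(Z_1)z .$$
The inverse is defined on these modes by Lemma 7. Then $\mathcal H''\dot Z=O(\varepsilon^2)$, and expanding gives
$$\langle z\cdot\mathcal H''\dot Z\rangle=2\Theta_k\varepsilon^2+O(\varepsilon^3),$$
where $\Theta_k+\Omega_2$ is the coefficient of $b^2$ in $H^{\rm eff}(Z_1+bz)$.

The vectors $(2k_1,0)$, $(0,2k_2)$ and $2k$ lie outside $S_2$, by (1.2), and $H_3'(z)$ has mean zero. So this coefficient is the sum of the four pair interactions computed in Step 1:
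$$\Theta_k=-\Omega_2+\frac{\kappa(n,\xi_+)+\kappa(n,\xi_-)}n,\qquad n^2\xi_\pm=k\cdot K_\pm.\tag{5.3}$$

We construct a second variation from $\phi=T\phi_k$. By (4.3) and (4.4),
$$d_k=O(\varepsilon^2),\qquad \mathbf L\phi=d_ke_k+O(\varepsilon^3).$$
Use (3.2) and (3.3) with $f=0$ and $\dot\mu=0$. With $c_k=\cos(k_1y_1)\cos(k_2y_2)$, they give
$$\zeta=-\nu_0k_1c_k+O(\varepsilon),\qquad \dot F_1=-d_kk_1n^{-2}c_k+O(\varepsilon^3).$$
These expansions also hold in graph coordinates, because the change of variables is $\mathrm{id}+O(\varepsilon)$ and $F_1=O(\varepsilon^6)$. Multiply the variation by $-2/(\nu_0k_1)$ and use $U^2=\nu_0+O(\varepsilon^2)$. We obtain $\dot Z'=z+O(\varepsilon)$ with
$$\mathcal H''\dot Z'=(2n^{-2}d_kc_k,\,0)+O(\varepsilon^3).$$
The first component of $z$ is $2c_k$, and $\langle4c_k^2\rangle=1$. The symmetry $\langle\dot Z\cdot\mathcal H''\dot Z'\rangle=\langle\dot Z'\cdot\mathcal H''\dot Z\rangle$ now gives
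$$n^{-2}d_k=2\Theta_k\varepsilon^2+O(\varepsilon^3).$$

**Step 3: the sign.** Since $n^2\pm\xi\le|k\pm K'|\le n^2+1$, we have
$$\ell(k-K')\ge2n-1-\xi>0,\qquad -(2n+1-\xi)\le\ell(k+K')<0 .$$
Insert these bounds in (5.2) and use the identity
$$3+\xi^2-4n\xi+\frac{2(n-1)^2(1+\xi)^2}{2n-1-\xi}-\frac{2(n+1)^2(1-\xi)^2}{2n+1-\xi}=\frac{(1-\xi^2)^2}{(2n-\xi)^2-1}.$$
For $n\ge2$ we have $(2n-\xi)^2-1\ge n^2(\frac{15}4-2|\xi|)\ge3n^2(1-\xi^2)$. Therefore
$$\kappa(n,\xi)\ge n^2\xi-\frac{n^3(1-\xi^2)^2}{4((2n-\xi)^2-1)}\ge n^2\xi-\frac n{12}.$$
Also $n^2(\xi_++\xi_-)=2nc^2$. So (5.3) and (1.3) give
$$\Theta_k\ge\frac13-c(1-c)\,\frac{2-3c^2-c^3}{2-c}\ge\frac13-\frac14\cdot\frac{13}{12}=\frac1{16},$$
where we used $c-3c^2\le\frac1{12}$. This proves (a).

**Step 4: proof of (b).** The number $\nu_2$ does not depend on $J$, so take $J=2$. Then the coefficients of $\bar w$ are continuous in $\theta$, and the constants in Sections 2–4 are locally uniform in $\theta$.

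At a root $k$ as in (a), we have $L_{\bar\nu}(k)=n^2\nu_2\varepsilon^2+O_k(\varepsilon^4)$. So (4.4) and (a) give $\nu_2\ge\frac18-C/n^2$ at that angle.

Given any $\theta$ and any large $n$, choose $m\equiv n \bmod 2$ with $|m-n^2/s|\le1$. By (1.2), the pair $(n,m)$ gives a root for an angle $\theta_n$, and $\theta_n\to\theta$. Continuity of $\nu_2$ gives (b). ∎

Positivity of $\nu_2$ was obtained by a different computation in [IP1, Lemma 3.7].

## 6. An approximate inverse

We impose the conditions
$$|d_k(w)|\ge\gamma_k:=\varepsilon^{\min(n,J)+1/4}e^{-\sqrt n}\qquad\text{for every singular }k.\tag{6.1}$$
Fix a small $r$ and put $\gamma=r^{J+1/4}$. For a family indexed by $\varepsilon$ in a subset of $[r/2,r]$, define
$$\|f\|^*_{\sigma,t}=\sup_\varepsilon\|f\|_{\sigma,t}+\gamma\operatorname{Lip}f,$$
where the Lipschitz constant in $\varepsilon$ is taken in $A_{\sigma,t}$.

**Proposition 10.** *To each admissible $w$ satisfying (6.1) one can attach a real linear operator $\mathcal R(w)$ with the following property. For any family of such $w$ with $\operatorname{Lip}w\le C$, any $f$ with the parities of $F$, and $0<\delta\le\frac14$,*
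$$\|\mathcal Rf\|^*_{\sigma-\delta,2}\le e^{C/\delta}\gamma^{-1}\|f\|^*_{\sigma,0},\tag{6.2}$$
$$\|F'(w)\mathcal Rf-f\|^*_{\sigma-\delta,0}\le e^{C/\delta}\gamma^{-1}\|F(w)\|^*_{\sigma,0}\|f\|^*_{\sigma,0}.\tag{6.3}$$

*Proof.* Define $\mathcal M=\mathcal M(w)$ on oe functions by
$$\mathcal Me_k=(L_\nu+R)e_k\quad(k\ne K),\qquad \mathcal Me_K=T^{-1}q^{-1}Yu_3=-\frac{2\varepsilon}ce_K+O(\varepsilon^2).$$
Let $\mathcal Se_k=\phi_k$ for singular $k$, and $\mathcal Se_k=e_k$ otherwise. By (4.2), $|\mathcal S-I|_{\sigma,0}\le C\varepsilon$. Let $\mathcal D$ be diagonal, with entry $d_k$ at a singular site, $-2\varepsilon/c$ at $K$, and $L_\nu(k)$ elsewhere.

We claim that
$$\mathcal M\mathcal S=(I+E)\mathcal D,\qquad |E|_{\sigma,0}\le C\varepsilon^{3/4}.$$
This is checked column by column.

- At a singular site, $\phi_k$ has no $e_K$ component. So $Ee_k=\tau_k/d_k$, which is $O(\varepsilon^{3/4})$ by (4.4) and (6.1).
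- At $K$, the column of $E$ is $O(\varepsilon)$.
- At any other site, $Ee_k=Re_k/L_\nu(k)$, which is $O(\varepsilon)$ by (4.1) and Lemma 6.

Hence $\mathcal M$ has the two-sided inverse $\mathcal S\mathcal D^{-1}(I+E)^{-1}$ on analytic functions. The entries of $\mathcal D^{-1}$ are at most $C\gamma^{-1}e^{\sqrt{[k]}}$. By (2.1),
$$\|\mathcal M^{-1}f\|_{\sigma'-\delta,0}\le e^{C/\delta}\gamma^{-1}\|f\|_{\sigma',0}\qquad(\delta<\sigma'\le\sigma).$$
The same bound holds in the starred norms. To see this, apply
$$\mathcal M(w)^{-1}-\mathcal M(w')^{-1}=\mathcal M(w)^{-1}\big(\mathcal M(w')-\mathcal M(w)\big)\mathcal M(w')^{-1},$$
with a loss of width $\delta/3$ in each factor. The middle factor has norm at most $e^{C/\delta}|\varepsilon-\varepsilon'|$.

Given $f$, put
$$\chi=\mathcal M^{-1}T^{-1}q^{-1}Yf_1,\qquad \dot\mu=(\chi)_K,\qquad \phi=T(\chi-\dot\mu e_K).$$
Then $\mathbf L\phi+\dot\mu Yu_3=Yf_1$. Define $\zeta$ by (3.2), with $f_1$ in place of $f$. Next apply (3.5) to the last two components of $f-F'(w)(\zeta\mathbf n,\dot\mu,0)$, obtaining $X$ and $\dot\nu$. Set
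$$\mathcal Rf=(\zeta\mathbf n+X^i\mathbf r_i,\ \dot\mu,\ \dot\nu).$$

This construction uses $\mathcal M^{-1}$ once, together with a fixed number of derivatives, bounded multipliers, and regular maps or their differentials. Dividing $\delta$ among these operations and using (2.1) proves (6.2).

By (3.3) and (3.4), the error $F'\mathcal Rf-f$ consists of $-v^i\partial_i\Lambda^{-1}\mathbf E\phi+X^i\partial_iF_1$ and the two terms in braces in (3.4). Each term is linear in $\phi$ or $X$ and contains a factor $F$ or a derivative of $F$. This proves (6.3). ∎

## 7. Proof of Theorem 1

Take $J=2$ if $\theta$ is resonant, and $J=M+1$ otherwise.

### The iteration

Start with $\mathcal E_{-1}=(0,\varepsilon_0)$ and $w^0=\bar w$. Given $w^j$ on $\mathcal E_{j-1}$, define
$$\mathcal E_j=\{\varepsilon\in\mathcal E_{j-1}:\ |d_k(w^j)|\ge(1+2^{-j})\gamma_k\text{ for all }k\text{ singular for }w^j\},$$
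and on $\mathcal E_j$ put
$$w^{j+1}=w^j-\mathcal R(w^j)F(w^j).$$
These definitions are pointwise in $\varepsilon$. We estimate them on an arbitrary interval $[r/2,r]$ with $r\le\varepsilon_0$.

Let $\sigma_0=1$ and $\sigma_{j+1}=\sigma_j-\frac1{4(j+1)^2}$, so that $\sigma_j>\frac12$. Put $x_j=\gamma^{-2}\|F(w^j)\|^*_{\sigma_j,0}$. Lemma 5 gives $x_0\le Cr^{3/2}$. As long as the iterates are admissible and uniformly Lipschitz, Proposition 10 and Taylor's formula give
$$x_{j+1}\le e^{C(j+1)^2}x_j^2 .$$
Since $\sum2^{-j}(j+1)^2<\infty$, it follows that
$$x_j\le(Cr^{3/2})^{2^j},\qquad \|w^{j+1}-w^j\|^*_{\sigma_{j+1},2}\le\gamma\,(Cr^{3/2})^{2^j}.\tag{7.1}$$
Summing these bounds gives
$$\|w^j-\bar w\|_{\sigma_j,2}\le Cr^{J+7/4},\qquad \operatorname{Lip}(w^j-\bar w)\le Cr^{3/2}.\tag{7.2}$$
For small $\varepsilon_0$, this preserves admissibility and the Lipschitz bound, so the induction closes.

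On the Borel set $\mathcal E=\bigcap_j\mathcal E_j$, the iterates converge in $A_{1/2,2}$ to a real zero of $F$ satisfying (7.2). The limit is Lipschitz on all of $\mathcal E$: for $\varepsilon'<\varepsilon/2$, use the first bound in (7.2).

The map $y\mapsto y+(u_1,u_2)$ is holomorphic and $O(\varepsilon)$-close to the identity on $|\operatorname{Im}y|<1/2$. It therefore has a holomorphic inverse on $|\operatorname{Im}x|<1/4$. Passing to graph coordinates gives conclusions 1 and 2.

### The excluded set

Say that $k$ *removes* $\varepsilon\in[r/2,r]$ at step $j$ if $\varepsilon\in\mathcal E_{j-1}$ and $k$ violates the condition defining $\mathcal E_j$. In that case $|d_k|<2\gamma_k\le2\varepsilon^{9/4}$. For any admissible $w$ and singular $k$, (4.4) gives
$$d_k=\ell(k)+n^2\big(\nu_2\varepsilon^2+O(\varepsilon^3)\big)+O(\varepsilon^2).\tag{7.3}$$
Fix a large $n_0\ge J$, and then take $\varepsilon_0$ small.

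**(A) A root of $\ell$ removes nothing.** For $n\ge n_0$, formula (7.3) and Proposition 9(b) give $d_k\ge n^2\varepsilon^2/16$. There are finitely many roots with $n<n_0$. For these, the same bound follows from Proposition 9(a), since $w^j-\bar w=O(\varepsilon^3)$. In both cases $d_k>2\gamma_k$.

Consequently, a site that removes a point satisfies
$$0<|\ell(k)|\le Cn^2r^2.\tag{7.4}$$
Let $n(r)$ be the least $n\ge2$ for which (7.4) has a solution. For each fixed $n$, the nonzero values of $|\ell|$ are bounded away from zero. So $n(r)\to\infty$ as $r\to0$, and we may assume $n(r)\ge n_0$. For each $n$, at most $Cn^2$ values of $m$ satisfy (7.4).

**(B) A site can remove a point at step $j$ only if $j<n$.** Suppose instead that $n\le j$. Since $|d_k|<2\gamma_k$, (4.4) gives $|L_{\nu^j}(k)|\le C\varepsilon^2$. By (7.1), $k$ was then also singular for $w^{j-1}$. By (4.5) and (7.1),
$$|d_k(w^j)-d_k(w^{j-1})|\le Cj^2\gamma\,(Cr^{3/2})^{2^{j-1}}\le2^{-j}\gamma_k .$$
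The condition at step $j-1$ now implies the condition at step $j$, a contradiction.

**(C) Each site removes little.** Suppose that $k$ removes both $\varepsilon$ and $\varepsilon'$ at step $j$. By (7.2) and $\nu_2\ge\frac18$, the two values of $L_\nu(k)$ differ by at least
$$n^2(r/8-Cr^{3/2})|\varepsilon-\varepsilon'|.$$
By (4.5) and (7.2), the two values of $\varrho_k$ differ by at most $C(r+r^2n^2)|\varepsilon-\varepsilon'|$. Since $n\ge n_0$,
$$|d_k(\varepsilon)-d_k(\varepsilon')|\ge\frac{rn^2}{16}|\varepsilon-\varepsilon'| .$$
So the set removed by $k$ at step $j$ has diameter at most $C\gamma e^{-\sqrt n}/(rn^2)$.

Summing over $j$, $m$ and $n$, we obtain
$$|[r/2,r]\setminus\mathcal E|\le C\frac\gamma r\sum_{n\ge n(r)}ne^{-\sqrt n}\le Cr^{J-3/4}e^{-\sqrt{n(r)}/2}.$$
Summing over dyadic intervals proves conclusion 3 for nonresonant $\theta$.

Under the hypothesis of conclusion 4, (7.4) gives $n(r)\ge C^{-1}r^{-2/(p+2)}$. This proves the exponential bound.

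### The arithmetic hypothesis

It suffices to consider $|\ell(k)|\le1$. Then $m\le Cn^2$, and
$$(|k|+n^2)\,\ell(k)=(m^2-n^4)-c^2(m^2-n^2).\tag{7.5}$$

If $c^2$ is rational, the nonzero values of the right side are bounded away from zero, so $p=2$ works. By (1.2), this covers every resonant angle, and it also gives conclusion 3 for those angles.

If $c$ is algebraic, Liouville's inequality applied to (7.5) gives some $p$.

Finally, suppose $|\ell(k)|<n^{-2}$. Then $m\ge n^2$, and (7.5) confines $c^2$ to an interval of length at most $8/m^2$. Since $\sum_{n\ge2}\sum_{m\ge n^2}m^{-2}<\infty$, the Borel–Cantelli lemma gives $p=2$ for almost every $\theta$. ∎

## 8. Proof of Corollary 2

Let $\mathcal F(\mathcal U,\mu)=0$, with $\mathcal U=(\psi,\eta)$, be the system of [IP1]. We use two results from that paper.

- The map $\mathcal F$ is smooth from $H^6$ to $H^5$ near $0$ [IP1, Lemma 1.1].
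- Along the Lipschitz family $\mathcal U_\varepsilon$ of solutions constructed there, for $\varepsilon$ in a set of density one, variations $\mathcal V$ with the diamond symmetries satisfy
$$\|\mathcal V\|_{H^2}\le C\varepsilon^{-2}\|\partial_{\mathcal U}\mathcal F(\mathcal U_\varepsilon,\mu)\mathcal V\|_{H^5}.$$
This is [IP1, Theorem 5.9], applied with a constant sequence $W_j$.

Here $\theta$ is nonresonant and $\Omega_2\neq0$. By (7.2), our values of $\mu$ have one-sided density one at $c^2$. The same therefore holds for the values of $\mu$ at which both families exist and the estimate above applies.

Take such a $\mu$. Rescale, and translate by half a period in $x_1$, so that the two families have the same normalization. In both families, $\mu-c^2=-2c^2\Omega_2\varepsilon^2+O(\varepsilon^4)$. So the two amplitudes differ by $O(\varepsilon^3)$. Both expansions begin with the terms $Z_1,Z_2$ of Section 5. Hence the difference $\mathcal V$ of the two waves is $O(\varepsilon^3)$ in $H^{10}$.

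Taylor's formula and interpolation give
$$\|\mathcal V\|_{H^2}\le C\varepsilon^{-2}\|\mathcal V\|_{H^6}^2\le C\varepsilon^{-2}\|\mathcal V\|_{H^{10}}\|\mathcal V\|_{H^2}\le C\varepsilon\|\mathcal V\|_{H^2}.$$
So $\mathcal V=0$ for small $\varepsilon$. ∎

## 9. Proof of Theorem 3

The fluid now occupies $-h<x_3<\eta$, with $\partial_3\Phi=0$ at the bottom. Put
$$L_\nu(k)=|k|\tanh(h|k|)-\nu k_1^2,\qquad \nu_0=c^{-2}\tanh h,\qquad \ell=L_{\nu_0},$$
and take $w_*=(0,\nu_0^{-1},\nu_0)$. Now $\Lambda=|D|\tanh(h|D|)$ at $u=0$. Four points in the proof of Theorem 1 change.

**Resonances.** For $k\in\mathcal Q\setminus\{K\}$, the function $h\mapsto\ell(k)$ is analytic. It is not identically zero, since otherwise its behaviour as $h\to0$ and $h\to\infty$ would give $|k|^2=n^2=|k|$. Discard the countably many zeros of these functions. Lemma 5 then holds for every $J$.

**Lemmas 4 and 6.** Use the coordinates $(y,z)+\chi(z)u(y)$, where $\chi=1$ near $0$ and $\chi=0$ near $-h$. Multiply $W^0$ by a cutoff that equals one near $0$ and is supported where $\chi=1$. This adds only exponentially small terms to the residual. Define $f$ by integration from $-h$.

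The Neumann series still converges, because $\sum_l\varpi(l)\sup_z|(\mathbb A-I)_l|$ is small. The equation $\Pi H=0$ now includes the bottom condition. So Lemma 4 holds. Lemma 6 follows as before, because $|k|\tanh(h|k|)-|k|$ is bounded.

**Separation.** Fix a large $n_1\ge J/\tanh h$. Since there are no resonances, we can shrink $\rho$ and the disc about $\nu_0$ so that $|L_\nu(k)|<2\rho$ and $k\ne K$ force $n\ge n_1$.

The proof of Lemma 7 then works with radius $n\tanh h$ in place of $n$. Indeed, if $n'\ne n$, then
$$\big||l|-|k|\big|\ge\nu c^2(2n-1)-C>n\tanh h.$$
If $n'=n$, use that $x\tanh(hx)$ has derivative at least $\frac12$ for large $x$. Replace $e^{-\sqrt n}$ by $e^{-\sqrt{n\tanh h}}$ throughout.

**Detuning.** Without resonances, the measure estimate in Section 7 needs only $\nu_2\ne0$. The Taylor terms of $\Lambda$ are built from products, derivatives and $|D|\tanh(h|D|)$ [CS]. So $\nu_2$ is a rational function of finitely many numbers $\tanh(h|l|)$, $l\neq0$. Its denominators are these numbers and the values $\ell(l)$ for $l\in S_2\setminus\{0\}$. The latter do not vanish, because $2\tanh2h<4\tanh h$.

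Thus $\nu_2$ is analytic in $h\in(0,\infty)$. As $h\to\infty$, it tends to its deep-water value, which is at least $\frac18$. So it has at most countably many zeros, which we also discard.

With these changes, Sections 6 and 7 give the theorem. ∎
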